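\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\PD{{\rm PD}}
\def\piv{{\rm piv}}
\def\core{{\rm core}}
\def\e{{\rm e}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\centerline{\LARGE \bf Poisson-Dirichlet laws for random}
\vskip 2mm
\centerline{\LARGE \bf cycle factors of pseudo-random graphs}
\vskip 12mm

\noindent{\bf Summary.} We prove that the ranked cycle lengths of a uniform random $2$-factor of an $(n,d,\lambda)$-graph, divided by $n$, converge in law to the Poisson-Dirichlet distribution with parameter $1/2$ as soon as $\lambda/d\to0$, however slowly. For digraphs the parameter is $1$. More generally, we allow any weight $q>0$ per cycle, and we obtain the critical point and the law of the macroscopic loops for the loop $O(q)$ model on these graphs.
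\vskip 5mm
\noindent{\bf A.M.S. Classification.} 60 C 05, 05 C 48, 60 J 10, 82 B 20
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
Let $\theta>0$. Break off from a stick of unit length a fraction with density $\theta(1-u)^{\theta-1}$ on $]0,1[$, and repeat this independently on what is left. The lengths of the pieces, ranked in decreasing order, have the Poisson-Dirichlet law $\PD(\theta)$. It is classical that the normalized cycle lengths of a large uniform permutation are close to $\PD(1)$, and those of a large uniform $2$-regular graph to $\PD(1/2)$; see \cite{ABT}.

These limits are believed to be universal. Goldschmidt, Ueltschi and Windridge \cite{GUW}, Grosskinsky, Lovisolo and Ueltschi \cite{GLU} and Nahum {\it et al.} \cite{NCSOS} predicted that in models of random loops on a lattice of dimension at least three, the long loops are macroscopic and their lengths follow a Poisson-Dirichlet law; see Conjectures 1 and 2 in the survey \cite{Uel}. Theorems of this kind include those of Schramm \cite{Sch} for random transpositions and of Betz and Ueltschi \cite{BU} for annealed spatial permutations; see also the recent preprint \cite{Int} on the interchange process. The existence of macroscopic loops has been shown by Quitmann and Taggi \cite{QT} for loop soups on tori, and by Poudevigne \cite{Pou} and Klippel \cite{Kli} for interchange-type models on sparse random graphs.

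Our concern is the simplest loop model with hard constraints: a {\it cycle factor} of a given graph $G$, that is, a covering of its vertices by disjoint cycles, chosen uniformly at random. For a digraph, this is a uniform permutation among those which send every vertex to one of its out-neighbors. Rather little is known about its cycles when $G$ is sparse. Improving on Vishnoi \cite{Vis}, Christoph {\it et al.} \cite{CDGHMM} showed that a $d$-regular digraph on $n$ vertices yields $O(n(\log d)/d)$ cycles on average, and they asked which further features of the cycle structure of random permutations carry over to this setting. Adler and Haber \cite{AH} determined the law of the number of cycles when $G$ is itself a random regular graph. For deterministic graphs, the standard hypothesis of pseudo-randomness is that the non-trivial eigenvalues are bounded in absolute value by some $\lambda$ much smaller than $d$. Krivelevich and Sudakov \cite{KS} proved that $G$ then has a Hamilton cycle if $d/\lambda$ is roughly of order $\log n$ or more. Their conjecture that a large constant ratio is enough was settled twenty years later by Dragani\'c {\it et al.} \cite{DMMPS}. These are existence results, and they do not describe a typical cycle factor.

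We establish here the Poisson-Dirichlet prediction for all such graphs, under the sole assumption that $\lambda/d\to0$. If a cycle factor receives a weight $q>0$ for each of its cycles, then the normalized cycle lengths converge to $\PD(q)$ for digraphs and to $\PD(q/2)$ for graphs (Theorem \ref{T1}). There is no condition on the rate at which $\lambda/d$ decays, on the size of $d$ compared with $n$, or on the short cycles of $G$. The result also holds in any induced subgraph with a positive fraction of the vertices. This enables us to treat models in which vertices may be left uncovered, and to locate their phase transition (Corollary \ref{C1}). To our knowledge, even the presence of a cycle of length of order $n$ in a typical cycle factor was not known in this generality.

The usual explanation of the prediction \cite{GUW,GLU} is that local changes of the configuration split and merge the long loops in a mean-field fashion. It is not available to us, since $G$ may have large girth, in which case a cycle factor admits no local change at all. We instead cut a few edges and let the loose ends move. The moves are the rotations of P\'osa \cite{Pos}, with creation and absorption of cycles allowed, as in Broder's chain on near-perfect matchings \cite{Bro}. From Dragani\'c {\it et al.} \cite{DMMPS} we borrow two ideas: ends which are rotated inside disjoint vertex sets do not interfere, and one should first prune these sets so that they expand into their interior. The random coloring of the cycles is a familiar device for loop models (see e.g.\ \cite{CPS}). The main new ingredient is Lemma \ref{L2}. P\'osa's lemma says that rotations can bring an end to many places. Lemma \ref{L2} says that under the reversible measure of the rotations, the position of the end has a density which is bounded in $L^2$.

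\section{Some background}
This section fixes the notation and recalls the few standard facts that we use.

\subsection{Sampling from a partition of the unit mass}
Let ${\bf x}=(x_1\geq x_2\geq\cdots\geq0)$ be a random sequence with sum $1$. Given ${\bf x}$, draw $m$ independent integers with law ${\bf x}$, and partition $[m]=\{1,\ldots,m\}$ according to the ties among them. When ${\bf x}$ has law $\PD(\theta)$, any given partition with blocks of sizes $n_1,\ldots,n_k$ has probability
\begin{equation}\label{ESF}
\frac{\theta^k}{\theta(\theta+1)\cdots(\theta+m-1)}\prod_{i=1}^k(n_i-1)!\,,
\end{equation}
which is Ewens' sampling formula. By Kingman's continuity theorem (\cite{Kin}, or Proposition 2.9 in \cite{RFC}), random sequences ${\bf x}^{(n)}$ as above converge in law to $\PD(\theta)$, for the uniform distance, if and only if the laws of the sampled partitions of $[m]$ converge to \eqref{ESF} for every $m$.

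\subsection{Pseudo-random graphs and their cycle factors}
Throughout, $G$ has vertex set $V$ with $|V|=n$. It is either a simple $d$-regular graph, or a digraph without loops or parallel arcs in which all in-degrees and out-degrees are $d$. We write $yu$ for the arc from $y$ to $u$. In the undirected case an edge is viewed as a pair of opposite arcs, which are always added or deleted together; in-neighbors and out-neighbors are then just neighbors.

Let $A$ be the adjacency matrix and $J$ the $n\times n$ matrix of ones, and set
$$B=A/d-J/n\,,\qquad \eta=\|B\|\,,$$
where $\|\cdot\|$ is the Euclidean norm on $\mathbb{R}^V$ or the associated operator norm. Thus $\eta\leq\lambda/d$ for an $(n,d,\lambda)$-graph. We consider a sequence of graphs, or a sequence of digraphs, along which
$$\eta\to0\,.$$
Since ${\rm tr}\,B=-1$ and ${\rm tr}\,B^{\sf T}B=n/d-1$, we have $1/n\leq\eta$ and $1/d\leq\eta^2+1/n$. Hence $n\to\infty$ and $d\to\infty$. The symbol $o(\cdot)$ and the words ``for large $n$'' refer to this sequence. They may depend on the numerical parameters that have been fixed, but are uniform in all sets of vertices and subgraphs.

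Write $\deg(y,T)$ for the number of out-neighbors of $y$ in $T\subseteq V$. The bound $\|B{\bf 1}_T\|^2\leq\eta^2|T|$ gives, for every $b>0$,
\begin{equation}\label{mix1}
\#\big\{y\in V:\ \big|\deg(y,T)/d-|T|/n\big|\geq b\big\}\leq\eta^2n/b^2\,,
\end{equation}
and also
\begin{equation}\label{mix2}
\sum_{y\in T}\deg(y,T)\leq(|T|/n+\eta)\,d\,|T|\,.
\end{equation}
The same holds when all arcs are reversed.

Cycles have length at least $3$ in a graph. In a digraph they are directed and have length at least $2$. We denote by $c(F)$ the number of cycles of a subgraph $F$ whose components are cycles and paths. A {\it cycle factor} of $W\subseteq V$ is a family of vertex-disjoint cycles of $G$ which covers exactly $W$. Given $q>0$, and provided that $W$ has a cycle factor, we define a probability measure on the cycle factors of $W$ by
$$\P_{W,q}(F)=q^{c(F)}/Z\,,$$
where $Z$ is the normalizing constant. The choice $W=V$ is always possible for large $n$, by K\"onig's theorem for digraphs and by \cite{DMMPS} for graphs.

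\section{Some reversible rotation chains}
In this section we fix $q>0$, $a\in\,]0,1[$ and an integer $m\geq1$. The set $W$ has a cycle factor and is otherwise arbitrary.

\subsection{Cores}
Let $F$ be a subgraph of $G$ whose components are cycles and paths, and let $X,Y\subseteq V$ be disjoint. For $C\subseteq X$, define
$$\piv(C)=\{u\in Y:\ u\hbox{ has at least one in-neighbor in }F,\hbox{ and all of them lie in }C\}\,.$$
Call $C$ {\it robust} if $\deg(y,\piv(C))\geq ad$ for every $y\in C$. As $\piv(C)$ increases with $C$, a union of robust sets is robust. We denote the largest robust set by $\core(X,Y)$, and call $T(X,Y)=\piv(\core(X,Y))$ the set of {\it pivots}. Both sets increase with $X$ and $Y$, and they depend on $F$ only through its arcs that enter $Y$. Finally, put
$$E(T)=\{y\in V:\ \deg(y,T)<ad\}\,.$$

\begin{lemma}\label{L1}
{\rm (i)} If $|T|\geq2an$, then $|E(T)|\leq\eta^2n/a^2$.

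\noindent{\rm (ii)} For large $n$, if $|\piv(X)|\geq3an$, then $|T(X,Y)|\geq2an$.

\noindent{\rm (iii)} If $X'\supseteq X$ and $Y'\supseteq Y$ are disjoint, then $X'\setminus E(T(X,Y))\subseteq\core(X',Y')$.
\end{lemma}

\proof Part (i) follows from \eqref{mix1}. For (iii), observe that if $y\in X'\setminus E(T(X,Y))$, then $\core(X,Y)\cup\{y\}$ is robust for the pair $(X',Y')$.

For (ii), start from $C=X$ and, as long as $C$ is not robust, remove from it a vertex of $E(\piv(C))$. Each removal makes $\piv(C)$ lose at most two elements. So after $r\leq an/2$ removals we still have $|\piv(C)|\geq2an$. All the vertices removed so far belong to $E(\piv(C))$, because $\piv(C)$ has been decreasing, and thus $r\leq\eta^2n/a^2$ by (i). For large $n$ we have $\eta^2n/a^2+1\leq an/2$, so the procedure stops after at most $\eta^2n/a^2$ removals. It has then produced a robust set with $|\piv(C)|\geq2an$. \QED

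\subsection{States and rotations}
A {\it state} consists of the following data.
\begin{itemize}
\item A partition of $W$ into two sets $X$ and $Y$.
\item A subgraph $F$ of $G$ with vertex set $W$, whose components are cycles and exactly $m$ paths. The paths have $2m$ distinct ends, which lie in $X$ and are numbered $h_1,\ldots,h_{2m}$. In the directed case, $h_j$ is a terminal vertex for odd $j$ and an initial vertex for even $j$.
\item A partition of $W$ into color classes $U_0,U_1,\ldots,U_{2m}$ such that every cycle has a single color, and such that the path with ends $h_i$ and $h_j$ is made of a segment of color $i$ containing $h_i$, then a possibly empty segment of color $0$, and then a segment of color $j$ containing $h_j$.
\end{itemize}
The {\it weight} of the state is
$$w=2^{-|W|}\,p^{c(F)}\,,\qquad\hbox{where }p=q/(2m+1)\,.$$
Its {\it pairing} $\mu$ is the perfect matching of $[2m]$ which records the ends that belong to the same path. In the directed case, only the matchings of odd with even indices are called pairings. We say that an arc is {\it plain} if both its ends are in $X$. Adding or deleting plain arcs has no effect on cores and pivots.

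For $j\in[2m]$, set $C_j=\core(X\cap U_j,Y\cap U_j)$ and $T_j=T(X\cap U_j,Y\cap U_j)$. In the directed case, {\it everything which concerns an even index $j$ is to be understood after reversing all the arcs of $G$ and $F$}. The state is {\it regular} if
$$h_j\in C_j\quad\hbox{and}\quad|T_j|\geq2an\qquad\hbox{for all }j\in[2m]\,.$$

Consider a regular state and an index $j$, and put $y=h_j$. Choose $u\in T_j$ such that $yu$ is an arc of $G$ but not of $F$, and then an in-neighbor $y'$ of $u$ in $F$. The corresponding {\it $j$-rotation}, with pivot $u$, replaces $F$ and $h_j$ by
$$F'=F+yu-y'u\,,\qquad h_j'=y'\,,$$
and leaves the other data as they are. Note that $y'\in C_j$, so that only arcs inside $U_j$ are modified. After the rotation, $y'$ is the only vertex of $U_j$ which lacks an arc, and $U_j$ is still linked to its complement by the same single edge. We thus obtain a state with the same pairing, and the number of cycles has changed by at most one.

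The cores and the pivots do not change either. Indeed, $u$ is the only vertex of $Y$ whose arcs are modified, and its in-neighbors lie in $C_j$ both before and after. Hence $\piv(C)$ is the same for $F$ and $F'$ whenever $C\supseteq C_j$. This shows first that $C_j$ is contained in the new core, and next that the new core is robust for $F$, so the two cores are equal. In particular the new state is regular, and the rotation can be undone by another $j$-rotation.

The regular states are therefore partitioned into {\it orbits} under the rotations. The $j$-rotations act only on $\omega_j=(F[U_j],h_j)$, where $F[U_j]$ is the restriction of $F$ to $U_j$. Within an orbit, which of them are allowed depends only on $\omega_j$. So an orbit is a product
$$O=\Omega_1\times\cdots\times\Omega_{2m}\,,$$
on which $w$ is proportional to $\prod_jp^{c(F[U_j])}$. We write $w(O')$ for the total weight of a set $O'$ of states, and $\P_O=w(\cdot)/w(O)$. Under $\P_O$, the coordinates $\omega_1,\ldots,\omega_{2m}$ are independent. We come to the key estimate.

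\begin{lemma}\label{L2}
There is a constant $K=K(a,m,q)$ such that for large $n$, every orbit $O$ and every $j\in[2m]$,
$$\sum_{y\in V}\P_O(h_j=y)^2\leq K^2/n\,.$$
\end{lemma}

\proof We freeze all the coordinates but $\omega=\omega_j$, and write $h(\omega)$ for $h_j$. Put $r=\max(p,1/p)$ and $\kappa=4r/a$, and take $n$ so large that $ad\geq2$ and $\eta\leq1/(40\kappa)$.

The end $h(\omega)\in C_j$ can use between $ad-1\geq ad/2$ and $d$ pivots, and each of them gives one or two rotations. Let $\sigma(\omega)$ be the sum of $\min(w(\omega),w(\omega'))$ over the states $\omega'$ which result from these rotations. Then
$$\frac{ad}{2r}\,w(\omega)\leq\sigma(\omega)\leq2d\,w(\omega)\,.$$
Consider the Markov chain on $\Omega_j$ which performs the rotation from $\omega$ to $\omega'$ with probability $\min(w(\omega),w(\omega'))/\sigma(\omega)$. It satisfies detailed balance with respect to the probability measure $\pi$ proportional to $\sigma$. By the bounds above, it uses any given pivot with probability at most $\kappa/d$, and the law of $\omega$ under $\P_O$ is at most $\kappa\pi$.

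We now build a Lyapunov function. Let $H_\omega$ be the identity plus the adjacency matrix of $F$ with orientations forgotten, a directed cycle of length $2$ being counted as a double edge. This is a symmetric nonnegative matrix with row sums at most $3$, so $\|H_\omega\|\leq3$. Fix a function $f\geq0$ on $V$, and let $v_\omega$ be the solution of
\begin{equation}\label{fix}
v_\omega=f+5\kappa\,|BH_\omega v_\omega|\,,
\end{equation}
where the absolute value is taken coordinatewise. As a function of $v_\omega$, the right-hand side has Lipschitz constant at most $15\kappa\eta\leq3/8$. So the solution exists, is unique, and satisfies
$$v_\omega\geq f\geq0\,,\qquad\|v_\omega\|\leq2\|f\|\,.$$

Consider a rotation from $\omega$ to $\omega'$ with pivot $u$, and write $y,v,H$ and $y',v',H'$ for the quantities attached to the two states. Subtracting the two instances of \eqref{fix} gives
$$\|v'-v\|\leq\tfrac38\|v'-v\|+\tfrac18\|(H'-H)v\|\,.$$
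Moreover
$$(H'-H)v=v(u)({\bf 1}_y-{\bf 1}_{y'})+(v(y)-v(y')){\bf 1}_u\,.$$
Therefore $\|v'-v\|\leq\frac14(v(y)+2v(u)+v(y'))$. Since $(Hv)(u)\geq v(u)+v(y')$, we deduce that
\begin{equation}\label{step}
v'(y')\leq v(y')+\|v'-v\|\leq\tfrac14v(y)+\tfrac54(Hv)(u)\,.
\end{equation}
Next we average over one step of the chain started from $\omega$. The pivot is an out-neighbor of $y$, so the mean of $(Hv)(u)$ is at most
$$\frac\kappa d\,(AHv)(y)=\kappa\,(BHv)(y)+\frac\kappa n\sum_{z\in V}(Hv)(z)\leq\frac15v(y)+\frac{6\kappa\|f\|}{\sqrt n}\,,$$
by \eqref{fix} and the Cauchy-Schwarz inequality. Together with \eqref{step}, this shows that the function $\Phi(\omega)=v_\omega(h(\omega))$ satisfies
$$\E\big(\Phi(\omega')\mid\omega\big)\leq\frac12\Phi(\omega)+\frac{15\kappa\|f\|}{2\sqrt n}\,.$$
As $\pi$ is invariant and $\Omega_j$ is finite, $\E_\pi(\Phi)\leq15\kappa\|f\|/\sqrt n$. Recalling that $f(h(\omega))\leq\Phi(\omega)$, we arrive at
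$$\E_O\big(f(h_j)\big)\leq15\kappa^2\|f\|/\sqrt n\,.$$
The choice $f(y)=\P_O(h_j=y)$ yields the statement with $K=15\kappa^2$. \QED

\subsection{Closing the paths}
Call a state {\it closable} if for every $k\in[m]$, $e_k=h_{2k-1}h_{2k}$ is an arc of $G$ which is not in $F$.

\begin{lemma}\label{L3}
Let $O$ be an orbit and $O'=\Omega_1'\times\cdots\times\Omega_{2m}'$ a product subset of $O$. The total weight of the closable states in $O'$ is
$$(d/n)^m\big(w(O')+o(1)\,w(O)\big)\,,$$
where $o(1)$ is uniform in $O$ and $O'$.
\end{lemma}

\proof The arcs of $F$ between different colors are the same throughout $O$. Let $A'$ be the matrix obtained by removing them from $A$, so that $\|A'-A\|\leq2$. Put $f_j(y)=\P_O(\omega_j\in\Omega_j',\,h_j=y)$. By independence, the weight that we seek is $w(O)\prod_k\langle f_{2k-1},A'f_{2k}\rangle$. Lemma \ref{L2} gives $\|f_j\|\leq K/\sqrt n$, and hence
$$\Big|\frac nd\langle f_i,A'f_j\rangle-\P_O(\omega_i\in\Omega_i')\,\P_O(\omega_j\in\Omega_j')\Big|\leq K^2(\eta+2/d)=o(1)\,.$$
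It remains to multiply these $m$ estimates. \QED

Adding $e_1,\ldots,e_m$ to a closable state produces a cycle factor $\bar F$ of $W$, and
$$c(\bar F)=c(F)+c(\mu)\,,$$
where $c(\mu)$ is the number of cycles formed by $\mu$ together with the matching $\{1,2\},\{3,4\},\ldots$ In the converse direction, the state is determined by $\bar F$, the arcs $e_1,\ldots,e_m$, the partition $(X,Y)$, the lengths of the segments of colors $1,\ldots,2m$, and the colors of the $c(F)$ cycles that contain no $e_k$. Summing $w$ over $(X,Y)$ and over these colors gives at most $q^{c(F)}$. So the closable states have total weight at most $K_1Zn^{3m}$, with $K_1=2^m\max(1,q^{-m})$. Applying Lemma \ref{L3} with $O'=O$ and summing over the orbits, we get for large $n$
\begin{equation}\label{total}
w(\hbox{all regular states})\leq2K_1(n/d)^m\,Z\,n^{3m}\,.
\end{equation}

\section{Limit laws for the cycle lengths}
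From now on, $\theta=q$ in the directed case and $\theta=q/2$ in the undirected case. Our main result is the following.

\begin{theorem}\label{T1}
Let $q>0$ and suppose that $\eta\to0$. Consider sets $W\subseteq V$ which have a cycle factor and satisfy $\liminf|W|/n>0$. Let $\ell_1\geq\ell_2\geq\cdots$ be the lengths of the cycles of a cycle factor with law $\P_{W,q}$, followed by zeros. Then
$$\big(\ell_1/|W|,\ \ell_2/|W|,\ \ldots\big)\quad\hbox{converges in law to }\PD(\theta)\,.$$
\end{theorem}

We first show that almost all vertices lie on macroscopic cycles. The idea is that a loose end finds far more ways of absorbing a short cycle than of emitting one.

\begin{proposition}\label{P1}
For every $\eps\in\,]0,1[$,
$$\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \P_{W,q}\big(\hbox{the cycles of length at most $\delta n$ cover at least $\eps n$ vertices}\big)=0\,.$$
\end{proposition}

\proof We use Section 3 with $m=1$ and $a=\eps/120$, so $p=q/3$. The number $\delta$ is small in terms of $\eps$ and $q$, and then $n$ is large. In the undirected case we orient every cycle by some fixed rule, and ``the arcs of a cycle'' are those that follow this orientation.

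On the event in the statement, let $L$ be the least element of $\{1,2,4,\ldots\}$ such that the cycles of length at most $2L$ cover at least $\eps n/2$ vertices. Then the cycles with length in $]L,\delta n]$ also cover at least $\eps n/2$ vertices, and in particular $L<\delta n$. Fix such a value of $L$ and denote by ${\mathcal F}_L$ the corresponding part of the event.

The {\it stock} of a state is the number of plain arcs on its cycles of color $0$ and length at most $2L$. It is constant on each orbit. Let $M(s)$ be the total weight of the regular states with stock at least $s$.

\medskip\noindent{\it Opening a cycle.} Take $\bar F\in{\mathcal F}_L$. Put each vertex of $W$ in $X$ or $Y$, and give each cycle a color in $\{0,1,2\}$, all uniformly and independently. Consider the following four numbers:
\begin{itemize}
\item the number of plain arcs on cycles of color $0$ and length at most $2L$;
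\item the number of plain arcs on cycles of color $0$ and length in $]L,\delta n]$;
\item for $j=1$ and $j=2$, the number of vertices of $Y$ which lie on a cycle of color $j$ and length at most $\delta n$, and whose neighbors along this cycle are in $X$.
\end{itemize}
Each has mean at least $\eps n/24$. Each is a sum of independent contributions from cycles of length at most $2\delta n$, a contribution being at most the length of the cycle, so its variance is at most $2\delta n^2$. For small $\delta$, Chebyshev's inequality shows that with probability at least $1/2$ all four are at least $\eps n/40=3an$.

Suppose that this occurs. By Lemma \ref{L1}, for $j=1,2$ the cycles of color $j$ provide a set of at least $2an$ pivots, whose exceptional set $E_j$ has $o(n)$ elements. Hence at least $\eps n/50$ of the arcs counted by the second number have the form $h_1h_2$ with $h_1\notin E_1$ and $h_2\notin E_2$. Delete one of these arcs. On the resulting path, recolor a segment at $h_1$ with color $1$ and a disjoint segment at $h_2$ with color $2$. The path has more than $L$ vertices, so this can be done in at least $L^2/2$ ways.

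We get a closable state, which is regular by Lemma \ref{L1}(iii) and the monotonicity of the pivots. Its stock is at least $\eps n/40-2L\geq\eps n/50$. Its weight is $1/p$ times the product of $q^{c(\bar F)}$ and of the probability of our random choices. Different choices give different states. By Lemma \ref{L3}, the closable states carry at most a fraction $2d/n$ of the weight of any orbit, and therefore
\begin{equation}\label{open}
M(\eps n/50)\geq\frac n{2d}\cdot\frac{Z\,\P_{W,q}({\mathcal F}_L)}{2p}\cdot\frac{\eps n}{50}\cdot\frac{L^2}2\,.
\end{equation}

\medskip\noindent{\it Absorbing a cycle.} We claim that
\begin{equation}\label{double}
M(s-2L)\geq2M(s)\qquad\hbox{for all }s\geq\eps n/100\,.
\end{equation}
Put $\gamma=1200\,\delta/\eps$ and consider an orbit $O$ with stock at least $s$. An arc $y'u$ of a cycle $\Gamma$ of color $0$ and length at most $2L$ is called {\it useful} if
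$$y'u\hbox{ is plain},\qquad y'\notin E(T_1),\qquad\deg(y',\Gamma)\leq\gamma d\,.$$
By \eqref{mix2}, the sum of $\deg(y',\Gamma)$ over all these cycles $\Gamma$ and all $y'\in\Gamma$ is at most $(2\delta+\eta)dn\leq3\delta dn$. So the third condition fails for at most $\eps n/400$ arcs. The second fails for $o(n)$ arcs, by Lemma \ref{L1}(i). Thus the set $D$ of the terminal vertices $u$ of the useful arcs has at least $\eps n/200$ elements. This set depends only on $O$, and Lemma \ref{L2} gives
$$\E_O\big(\deg(h_1,D)\big)\geq d\,(|D|/n-K\eta)\geq\eps d/400\,.$$

Take a state in $O$ and an out-neighbor $u\in D$ of $h_1$, and let $y'u$ be the corresponding useful arc, on the cycle $\Gamma$. Add $h_1u$, delete $y'u$, and give color $1$ to the vertices of $\Gamma$. This produces a state in which the path has been extended through $\Gamma$, from $u$ to the new end $y'$. Only plain arcs have been modified, $U_1$ has grown and $U_2$ is unchanged. As $y'\notin E(T_1)$, Lemma \ref{L1}(iii) shows that the new state is regular. The weight has been divided by $p$, and the stock has decreased by at most $2L$.

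The initial state can be recovered from the new one and from $u$. Now $u$ is an out-neighbor of $y'$ in $G$, and the portion of the new path from $u$ to $y'$ contains at most $\gamma d$ out-neighbors of $y'$. So if we list the out-neighbors of $y'$ in the order in which they are met along the path starting from $y'$, then $u$ is among the first $\gamma d$. Each new state is thus obtained at most $\gamma d$ times. Summing over the orbits, we find
$$M(s-2L)\geq\frac{\eps}{400\,p\,\gamma}\,M(s)\,,$$
and \eqref{double} follows when $\delta$ is small.

\medskip\noindent{\it Conclusion.} Starting from $s=\eps n/50$, we may apply \eqref{double} at least $\eps n/(200L)$ times. Comparing with \eqref{total} and \eqref{open}, we obtain
$$\P_{W,q}({\mathcal F}_L)\leq\frac{800\,pK_1}{\eps}\Big(\frac nL\Big)^2\,2^{-\eps n/(200L)}\,.$$
The possible values of $n/L$ form a geometric progression with ratio $2$ and exceed $1/\delta$. So the sum of these bounds over $L$ tends to $0$ with $\delta$, uniformly in $n$. \QED

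\noindent{\bf Proof of Theorem \ref{T1}:}\hskip10pt Fix $m\geq2$ and a small $\eps>0$. Set $L=\lfloor\eps n\rfloor$ and use Section 3 with $a=\eps/90$. Call a state {\it long} if each of its segments of colors $1,\ldots,2m$ has more than $L$ and at most $2L$ vertices. The long states of an orbit form a product subset. For a pairing $\mu$, let $M_\mu$ be the total weight of the long regular states with pairing $\mu$, and $N_\mu$ the total weight of those which are also closable.

Permuting the numbers of the ends, together with the corresponding colors, preserves weights, length and regularity, provided that in the directed case the permutation respects parity. These permutations act transitively on the pairings, so $M_\mu=M$ does not depend on $\mu$. Lemma \ref{L3} and \eqref{total} now yield
\begin{equation}\label{sym}
N_\mu=(d/n)^mM+o(Zn^{3m})\,.
\end{equation}

We next evaluate $N_\mu$ in terms of a random cycle factor $\bar F$ with law $\P_{W,q}$. It has $R$ arcs, where $R=|W|$ in the directed case and $R=2|W|$ in the undirected case. Given $\bar F$, choose uniformly and independently the partition $(X,Y)$, a color in $\{0,\ldots,2m\}$ for each cycle, and $m$ arcs $e_k=h_{2k-1}h_{2k}$ of $\bar F$. Delete these arcs, and disregard the colors of the cycles that contained them. Let $\xi_\mu$ be the number of ways of choosing the $2m$ segment lengths so as to obtain a long regular state with pairing $\mu$. The description of closable states given after Lemma \ref{L3} shows that
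\begin{equation}\label{exact}
q^{c(\mu)}N_\mu=Z\,R^m\,\E(\xi_\mu)\,.
\end{equation}

Let ${\mathcal S}$ be the event that the deletion creates $m$ paths with at least $4L$ vertices each, and ${\mathcal S}_\mu$ the event that in addition the pairing is $\mu$. If ${\mathcal S}$ fails, then some $e_k$ lies on a cycle of length less than $4L$, or two of the chosen arcs are within distance $4L$ along the same cycle. The latter has probability at most $m^2(8L+1)/|W|$. So Proposition \ref{P1} gives
\begin{equation}\label{spread}
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \P({\mathcal S}^c)=0\,.
\end{equation}

We check that regularity costs nothing. On each cycle of $\bar F$ of length at least $4L$, place one after the other as many disjoint blocks of $\lfloor L/3\rfloor$ consecutive vertices as possible. There are at most $4/\eps$ blocks in all, and any $L$ consecutive vertices of such a cycle include a whole block. In a given block, the number of inner vertices which lie in $Y$ and have both their neighbors in $X$ has mean $(1+o(1))\eps n/24$ and variance $O(n)$. With probability $1-o(1)$, it is therefore at least $3an$ for every block. By Lemma \ref{L1}, each block then provides at least $2an$ pivots for each of the two orientations, and the union of all the exceptional sets has $o(n)$ elements. Given $\bar F$ and $(X,Y)$, each $h_j$ is uniform on $W$, so with probability $1-o(1)$ no $h_j$ is exceptional.

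When all this holds, and if ${\mathcal S}_\mu$ occurs and all the $h_j$ are in $X$, then each of the $L^{2m}$ choices of lengths defines a state. In this state every $U_j$ with $j\geq1$ contains a block, so it is regular by Lemma \ref{L1}(iii). Thus $\xi_\mu=L^{2m}$. In any case $\xi_\mu\leq L^{2m}$. Furthermore $\xi_\mu$ vanishes on ${\mathcal S}\setminus{\mathcal S}_\mu$, and also unless the $h_j$ are distinct and all in $X$. As $2m$ given vertices are all in $X$ with probability $4^{-m}$, we conclude that
$$\P({\mathcal S}_\mu)-o(1)\leq4^mL^{-2m}\,\E(\xi_\mu)\leq\P({\mathcal S}_\mu)+\P({\mathcal S}^c)\,.$$

Combine this with \eqref{sym} and \eqref{exact}, and note that $n^{3m}/(R^mL^{2m})$ stays bounded for fixed $\eps$. We obtain a number $t$, which does not depend on $\mu$, such that
$$\big|\P({\mathcal S}_\mu)-t\,q^{c(\mu)}\big|\leq\P({\mathcal S}^c)+o(1)\qquad\hbox{for every pairing }\mu\,.$$
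Summing over $\mu$ identifies $t$, and then \eqref{spread} entails
\begin{equation}\label{pairing}
\lim_{\eps\to0}\ \limsup_{n\to\infty}\ \Big|\P({\mathcal S}_\mu)-\frac{q^{c(\mu)}}{\sum_\nu q^{c(\nu)}}\Big|=0\,,
\end{equation}
where $\nu$ runs over all pairings.

Finally, let $\Pi$ be the partition of $[m]$ in which $k$ and $k'$ are in the same block when $e_k$ and $e_{k'}$ lie on the same cycle of $\bar F$. This is the partition sampled from $(\ell_i/|W|)_{i\geq1}$ as in Section 2.1, and its law does not involve $\eps$. On ${\mathcal S}_\mu$ it is determined by $\mu$ and has $c(\mu)$ blocks. A given partition with blocks of sizes $n_1,\ldots,n_k$ comes from $\prod_i(n_i-1)!$ pairings in the directed case, and from $2^{m-k}\prod_i(n_i-1)!$ pairings in the undirected case. By \eqref{spread} and \eqref{pairing}, the law of $\Pi$ converges to the probability measure proportional to $\theta^k\prod_i(n_i-1)!$, that is, to \eqref{ESF}. Kingman's continuity theorem completes the proof. \QED

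It may be useful to compare the argument with the split and merge heuristic. Formula \eqref{pairing} is the balance relation that one would get if the $m$ chosen edges could be reconnected at will, each new cycle costing a factor $q$. In $G$ such a reconnection is usually impossible. What replaces it is that the loose ends are independent and spread out, so that all the ways of closing the paths become equally likely to be available. The factor $1/2$ in the undirected case comes from the two orientations in which a path can be inserted.

Since Theorem \ref{T1} applies to every sequence with $\eta\to0$, it can also be stated without a limit in $n$. Given $q$ and $\eps$, there is $\eta_0>0$ such that whenever $\eta\leq\eta_0$, the law of $(\ell_i/n)_{i\geq1}$ under $\P_{V,q}$ is within Prokhorov distance $\eps$ of $\PD(\theta)$. In this form it covers, for instance, all Ramanujan graphs of a fixed large degree which are not bipartite.

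We end with the model in which vertices need not be covered. For $\beta>0$, give to every family $F$ of vertex-disjoint cycles of $G$ a probability proportional to
\begin{equation}\label{loop}
(\beta/d)^{|F|}\,q^{c(F)}\,,
\end{equation}
where $|F|$ is the number of covered vertices. For graphs, this is the loop $O(q)$ model with edge weight $\beta/d$. For digraphs and $q=1$, it is the nearest-neighbor spatial random permutation, the uncovered vertices being the fixed points.

\begin{corollary}\label{C1}
Let $q,\beta>0$, suppose that $\eta\to0$, and put $\rho=\max(0,1-1/\beta)$. Under \eqref{loop}, $|F|/n$ converges in probability to $\rho$. If $\beta>1$, then the ranked cycle lengths of $F$, divided by $\rho n$, converge in law to $\PD(\theta)$.
\end{corollary}

\proof Given the set $W$ of covered vertices, $F$ has law $\P_{W,q}$. Theorem \ref{T1} holds for every sequence of sets $W$, and hence uniformly over those with $|W|\geq\rho n/2$ when $\rho>0$. So it suffices to prove the first assertion.

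The function $\varphi(x)=\int_0^x\log(\beta(1-t))\,{\rm d}t$ is continuous on $[0,1]$ and has its unique maximum at $\rho$. Let $Z_k$ be the sum of the weights \eqref{loop} over the families with $|F|=k$. It is enough to show that
\begin{equation}\label{free}
Z_k\leq\e^{n\varphi(k/n)+o(n)}\ \hbox{ uniformly in }k\,,\qquad\hbox{and}\qquad\sum_kZ_k\geq\e^{n\varphi(\rho)-o(n)}\,.
\end{equation}

For the upper bound, fix $\eps\in\,]0,1/3[$. Write the cycles of $F$ one after the other, each starting from its least vertex and in the order of these vertices. This gives a sequence $z_1,\ldots,z_k$. If there are $c$ cycles, their starting vertices and starting positions can be chosen in at most $\binom nc^2$ ways. Every other $z_i$ is an out-neighbor of $z_{i-1}$ that has not been used yet.

Cut $[k]$ into $O(1/\eps)$ intervals of at most $\eps n$ integers, and apply \eqref{mix1} to the set of vertices which are unused at the beginning of each interval. We see that along any sequence, there are at most $(1-i/n+3\eps)d$ choices for $z_i$, except for $o(n)$ indices $i$, for which there are at most $d$. The number of sequences is at most the largest value of the product of the successive numbers of choices. Hence
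$$Z_k\leq\e^{o(n)}\prod_{i=1}^k\beta\Big(1-\frac in+3\eps\Big)\ \sum_{c\geq0}\binom nc^2\Big(\frac q{3\eps d}\Big)^c\,.$$
The last sum is at most $(1+\sqrt{q/(3\eps d)})^{2n}=\e^{o(n)}$. As $\eps$ is arbitrary, the first part of \eqref{free} follows.

The lower bound is clear for $\beta\leq1$, because the empty family has weight $1$. Let $\beta>1$ and $0<\eps<\min(\rho,1-\rho)/10$. We grow a path by a random depth-first search. Suppose that $i$ vertices have been visited, and let $y$ be the last vertex of the current path. If $y$ has at least $(1-i/n-\eps)d$ unvisited out-neighbors, we append one of them, chosen uniformly. Otherwise we discard $y$ from the path. Whenever the path is empty, we start again from the least unvisited vertex. We stop when $k=\lfloor\rho n\rfloor$ vertices have been visited.

Cut the range of $i$ into $O(1/\eps)$ intervals of length at most $\eps n/2$. A vertex $y$ which is discarded during one of them satisfies $\deg(y,T)/d\leq|T|/n-\eps/2$, where $T$ is the set of vertices still unvisited at the end of the interval. By \eqref{mix1}, the total number of discarded vertices is at most some deterministic $b=o(n)$. So the final path has $k'\in[k-b,k]$ vertices, and its $l$-th vertex was among the first $l+b$ to be visited. There are $\e^{o(n)}$ possibilities for the ranks at which its vertices were visited. Any given path is thus the outcome with probability at most
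$$\e^{o(n)}\prod_{l=2}^{k'}\big((1-l/n-2\eps)d\big)^{-1}\,.$$
These probabilities add up to $1$. If a path with $k'$ vertices is given the weight $(\beta/d)^{k'}$, it follows that the possible outcomes have total weight at least
$$\exp\Big(n\int_0^\rho\log\big(\beta(1-t-2\eps)\big)\,{\rm d}t-o(n)\Big)\,.$$

By \eqref{mix1} again, each of these paths has an arc of $G$ from one of its last $\lceil\eps n\rceil$ vertices to one of its first $\lceil\eps n\rceil$ vertices. It can therefore be closed into a cycle after dropping $j_1\leq\eps n$ vertices at the beginning and $j_2\leq\eps n$ at the end. For given $j_1$ and $j_2$, a cycle $\Gamma$ arises from at most $2n\,d^{j_1+j_2}$ paths, each of weight $(\beta/d)^{|\Gamma|+j_1+j_2}$. So the total weight of the paths is at most
$$2n^3\beta^{2\eps n}\sum_\Gamma(\beta/d)^{|\Gamma|}\leq2n^3\beta^{2\eps n}q^{-1}\sum_kZ_k\,.$$
Letting $n\to\infty$ and then $\eps\to0$ gives the second part of \eqref{free}. \QED

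The assumption $\eta\to0$ is used in an essential way to make \eqref{fix} a contraction and to close the paths in Lemma \ref{L3}. Our argument does not decide what happens when $\eta$ is only bounded away from $1$, nor does it apply to the lattices for which the prediction was first made.

\begin{thebibliography}{99}
\bibitem{AH} K. Adler and S. Haber. The number of cycles in a random 2-factor of a random regular graph. arXiv:2611.24574.
\bibitem{ABT} R. Arratia, A.~D. Barbour and S. Tavar\'e. {\it Logarithmic Combinatorial Structures: a Probabilistic Approach}. European Mathematical Society, 2003.
\bibitem{RFC} J. Bertoin. {\it Random Fragmentation and Coagulation Processes}. Cambridge University Press, 2006.
\bibitem{BU} V. Betz and D. Ueltschi. Spatial random permutations and Poisson-Dirichlet law of cycle lengths. {\it Electron. J. Probab.} {\bf 16} (2011).
\bibitem{Bro} A.~Z. Broder. How hard is it to marry at random? (On the approximation of the permanent). {\it Proc. 18th ACM STOC} (1986).
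\bibitem{CPS} L. Chayes, L.~P. Pryadko and K. Shtengel. Intersecting loop models on $\mathbb{Z}^d$: rigorous results. {\it Nuclear Phys. B} {\bf 570} (2000).
\bibitem{CDGHMM} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel and A. M\"uyesser. Cycle-factors of regular graphs via entropy. arXiv:2507.19417.
\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov. Hamiltonicity of expanders: optimal bounds and applications. arXiv:2402.06603.
\bibitem{GUW} C. Goldschmidt, D. Ueltschi and P. Windridge. Quantum Heisenberg models and their probabilistic representations. {\it Contemp. Math.} {\bf 552} (2011).
\bibitem{GLU} S. Grosskinsky, A.~A. Lovisolo and D. Ueltschi. Lattice permutations and Poisson-Dirichlet distribution of cycle lengths. {\it J. Stat. Phys.} {\bf 146} (2012).
\bibitem{Int} Infinite cycles and the Poisson-Dirichlet law for random interchange. Preprint, arXiv:2612.42698.
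\bibitem{Kin} J.~F.~C. Kingman. The representation of partition structures. {\it J. London Math. Soc.} {\bf 18} (1978).
\bibitem{Kli} A. Klippel. Macroscopic loops in the random loop model on sparse random graphs. arXiv:2604.20514.
\bibitem{KS} M. Krivelevich and B. Sudakov. Sparse pseudo-random graphs are Hamiltonian. {\it J. Graph Theory} {\bf 42} (2003).
\bibitem{NCSOS} A. Nahum, J.~T. Chalker, P. Serna, M. Ortu\~no and A.~M. Somoza. Length distributions in loop soups. {\it Phys. Rev. Lett.} {\bf 111} (2013).
\bibitem{Pos} L. P\'osa. Hamiltonian circuits in random graphs. {\it Discrete Math.} {\bf 14} (1976).
\bibitem{Pou} R. Poudevigne. Macroscopic cycles for the interchange and quantum Heisenberg models on random regular graphs. arXiv:2209.13370.
\bibitem{QT} A. Quitmann and L. Taggi. Macroscopic loops in the Bose gas, Spin $O(N)$ and related models. arXiv:2201.04047.
\bibitem{Sch} O. Schramm. Compositions of random transpositions. {\it Israel J. Math.} {\bf 147} (2005).
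\bibitem{Uel} D. Ueltschi. Universal behaviour of 3D loop soup models. In {\it 6th Warsaw School of Statistical Physics}, Warsaw University Press, 2017. arXiv:1703.09503.
\bibitem{Vis} N.~K. Vishnoi. A permanent approach to the traveling salesman problem. {\it Proc. 53rd IEEE FOCS} (2012).
\end{thebibliography}

\end{document}
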